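\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\addtocounter{section}{-1}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newtheorem*{notation}{Notation}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}

\title[Semistable resolutions of unitary local models]{Semistable resolutions of local models for ramified unitary groups}
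\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct semistable resolutions of the local models of ramified unitary groups in odd residue characteristic, for every signature and every parahoric level. Apart from one family of levels in odd dimension, we decide when the resolution can be chosen equivariant.
\end{abstract}

\maketitle

\section{Introduction}

Let $L/L_0$ be a ramified quadratic extension of complete discretely valued fields with perfect residue field $k$ of characteristic $\neq2$. Put $\cO=\cO_L$ and fix a uniformizer $\pi$ with $\pi^2\in L_0$. Let $n\geq3$ and $m=\lfloor n/2\rfloor$. Equip $W=L^n$ with the hermitian form $\phi(e_i,e_j)=\delta_{i,n+1-j}$, conjugate-linear in the first variable. The standard lattices are
\[
\Lambda_i=\langle\pi^{-1}e_1,\dots,\pi^{-1}e_i,e_{i+1},\dots,e_n\rangle\quad(0\le i<n),\qquad\Lambda_{i+n}=\pi^{-1}\Lambda_i .
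\]
Let $I\subset\{0,\dots,m\}$ be non-empty; for even $n$ we require that $m\in I$ if $m-1\in I$. The similitudes of the chain $(\Lambda_j)_{j\in\pm I+n\mathbb Z}$ form a smooth group scheme $\cG_I$ \cite[Thm.~3.16]{RZ}. The neutral components $\cG_I^\circ$ are, up to conjugacy, the parahoric group schemes of $\mathrm{GU}(W,\phi)$.

Fix a signature $(r,s)$ with $r+s=n$ and $1\le s\le r$. The local model $M_I$ of Pappas and Rapoport \cite[\S1]{PR}, which we take over $\cO$ also when $r=s$, is a flat projective model of the Grassmannian $X=\Gr(s,W)$ with an action of $\cG_I$. A \emph{semistable resolution} is a projective morphism $\cX\to M_I$ which is an isomorphism on generic fibers, such that $\cX$ is regular and its special fiber is a reduced divisor with smooth components crossing normally.

For odd $n$ and $I=\{m\}$, Richarz \cite[Thm.~0.5]{Ri} constructs a modification $\mathcal M_s^\wedge$ of the wedge local model whose special fiber has $s+1$ generically smooth components. He shows that it is semistable for $s=1$, and asks whether this holds for all $s$ \cite[Rem.~5.3]{Ri}. The answer is negative.

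\begin{prop}\label{richarz}
For $s\geq2$ the generic fiber of $\mathcal M_s^\wedge$ is not dense. In particular $\mathcal M_s^\wedge$ is not semistable.
\end{prop}

Nevertheless semistable resolutions exist in every signature, and not only at this level.

\begin{thm}\label{main}
\emph{(i)} The local model $M_I$ has a $\cG_I$-equivariant semistable resolution in each of the following cases:
\begin{itemize}
\item[(a)] $0\in I$;
\item[(b)] $n$ is even and $m\in I$;
\item[(c)] $n$ is odd and $I=\{m\}$;
\item[(d)] $s=1$.
\end{itemize}
\emph{(ii)} If $s\geq2$ and $I$ contains neither $0$ nor $m$, then $M_I$ has no $\cG_I^\circ$-equivariant semistable resolution. This remains true after base change to any finite extension of $L$ with odd ramification index.
\end{thm}

Part (i) covers the Iwahori level and all special levels. In case (c) the special fiber of our resolution is a sum of $\lfloor s/2\rfloor+1$ smooth divisors. Using the projection $M_{I\cup\{0\}}\to M_I$ we obtain:

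\begin{cor}
Every $M_I$ has a semistable resolution, equivariant for $\cG_{I\cup\{0\}}$. If $n$ is even or $|I|=1$, then a $\cG_I^\circ$-equivariant one exists if and only if $s=1$ or $I\cap\{0,m\}\neq\varnothing$.
\end{cor}

Equivariance is what is needed to pass to Shimura varieties. The flat integral model of a unitary Shimura variety of level $\cG_I(\mathbb Z_p)$ at an odd ramified prime has a smooth morphism to the stack $[\cG_I\backslash M_I]$ (cf.~\cite[\S1]{PR}).

\begin{cor}\label{shimura}
In cases \emph{(a)--(d)}, every $\cO$-scheme which is smooth over $[\cG_I\backslash M_I]$ has a semistable resolution. Hence the corresponding Shimura varieties have semistable models over $\cO$.
\end{cor}

\begin{rem}
Theorem \ref{main} leaves one family undecided: $n$ odd, $s\geq2$, and $\{m\}\subsetneq I\subset\{1,\dots,m\}$. For these levels we have neither a $\cG_I$-equivariant construction nor an obstruction.
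\end{rem}

\begin{rem}
To our knowledge, semistable resolutions of $M_I$ had been published only for $s\le3$ and for very small $I$. For $s=1$ see Kr\"amer \cite{Kr}, Richarz \cite{Ri}, Yu \cite{Yu}, and, for general vertex lattices, Zachos--Zhao \cite{ZZ2} and He--Luo--Shi \cite{HLS}. Zachos \cite{Z} treats $s=2$ and $I=\{0\}$. Zachos and Zhao \cite{ZZ1} treat $s\le3$, $n$ even and $I=\{m\}$. In higher signature the splitting models of \cite{BH,BZZ} are flat but not semistable. Pappas conjectures that every local model has an equivariant regular resolution with possibly non-reduced normal crossings (cf.~\cite[\S8.4]{PRS}). For symplectic and orthogonal groups at maximal level see Yang--Zachos--Zhao \cite{YZZ1,YZZ2}.
\end{rem}

Our construction has two steps. For a single lattice we blow up the degeneracy loci of a bilinear form. This is the classical procedure for complete quadrics and complete skew forms \cite{DP,Th}, whose use for local models goes back to Faltings \cite{F}. The remaining lattices give an isotropic flag, and we are reduced to resolving the action of a cocharacter on a flag variety. Here we blow up Schubert strata in the special fiber, an idea of Genestier \cite{Ge} (see also \cite{Go}), and use contracting slices as in \cite{MP}. The main difficulty, dealt with in \S\ref{flags}, is that the slices have coordinates of weight $2$, while every exceptional divisor must have multiplicity one.

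\begin{notation}
A \emph{coordinate system} on an $\cO$-scheme is a family of functions defining a smooth morphism to an affine space over $\cO$, or to $\Spec\cO[x_1,\dots,x_d,t_1,\dots,t_e]/(x_1\cdots x_d-\pi)$. We constantly use the following fact. Blow up an ideal generated by some coordinates $g_i$, among which, in the second case, there is exactly one of the $x$'s. On a $\Gm$-torsor over the blow-up we have $g_i=\hat g\,g_i'$, the $g_i'$ generate the unit ideal, and replacing the $g_i$ by $\hat g$ and the $g'_i$ gives a coordinate system of the same kind. A \emph{subbundle} is a locally direct summand. We put $j^*=n+1-j$.
\end{notation}

\section{The local model}\label{model}

We recall the definition of $M_I$ and give a criterion for a scheme to map to it.

The operator $\Pi=\pi\otimes1$ splits $W\otimes_{L_0}L$ into eigenspaces $W_\pm$ with eigenvalues $\pm\pi$. They are in duality under the symmetric form $\frac12\mathrm{Tr}\,\phi$, and multiplication identifies $W_+$ with $W$. To $U\in X$ we attach the Lagrangian $\cE=U\oplus U'$, where $U'\subset W_-$ is the annihilator of $U\subset W_+$. Then $M_I$ is the closure of $X$ in $\prod_{i\in I}\Gr(n,\Lambda_i\otimes_{\cO_{L_0}}\cO)$.

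Let $\cY$ be a flat $\cO$-scheme with a morphism $\cY_L\to X$, and put $\cE_j=\cE\cap(\Lambda_j\otimes_{\cO_{L_0}}\cO_\cY)$. The morphism extends to $\cY\to M_I$ if and only if $\cE_i$ is a subbundle for all $i\in I$. By duality and periodicity, whether $\cE_j$ is a subbundle depends only on $\pm j$ modulo $n$. The extension is equivariant as soon as its generic fiber is.

Fix $j$. Let $f_1,\dots,f_n$ be the standard basis of $\Lambda_j$, and let $V$ be the $\cO$-span of the $f_l\otimes1$. Then $\Lambda_j\otimes\cO=V\oplus\Pi V$, and multiplication identifies $V$ with $\Lambda_j$. Let $b$ be the $\cO$-\emph{bilinear} form on $V$ with matrix $(c\,\phi(f_l,f_{l'}))$, where $c\in L^\times$ is chosen to make it integral. Decomposing into eigenvectors of $\Pi$ gives
\begin{equation}\label{E}
\cE=\{x+\Pi y\mid x+\pi y\in U,\ \ b(x-\pi y,U)=0\}.
\end{equation}

\begin{lem}\label{criterion}
Assume that $\cU=U\cap V_\cY$ is a subbundle. Then $u=x+\pi y$ identifies $\cE_j$ with the kernel of
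\[
\psi:\cU\oplus V_\cY\longrightarrow\cU^*,\qquad(u,y)\longmapsto b(u-2\pi y,-),
\]
and $\cE_j$ is a subbundle if and only if the image of $\psi$ is locally free.
\end{lem}

\begin{proof}
The first assertion is \eqref{E}. The second follows because $\cU\oplus V_\cY$ is a subbundle of $\Lambda_j\otimes\cO_\cY$.
\end{proof}

\section{Degenerations of flag varieties}\label{flags}

In this section we resolve the action of a cocharacter on an orthogonal or symplectic flag variety.

Let $(V,b)$ be a split perfect symmetric or alternating space over $\cO$, with isometry group $K$ and split maximal torus $T$. Let $Z$ be the scheme of isotropic flags of a given type. Let $\omega:\Gm\to T$ have weights in $\{-1,0,1\}$ on $V$, so that $|\langle\alpha,\omega\rangle|\le2$ for all roots $\alpha$. Let $y$ be the coordinate on $\A^1$.

For an $\cO[y]$-algebra $R$ without $y$-torsion put
\[
\cK(R)=\{g\in K(R)\mid\omega(y)^{-1}g\,\omega(y)\in K(R)\}.
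\]
Sending $g$ to $\omega(\kappa)^{-1}g\,\omega(\kappa)$ identifies $\cK(R)$ with the set of $\Gm$-equivariant morphisms $\Spec R[\kappa,\rho]/(\kappa\rho-y)\to K$; this is the interpolation of \cite{DG}. The latter functor is represented by an affine group scheme $\cK$ over $\A^1$. It is smooth by the lifting criterion, since $K$ is smooth and $\Gm$ is linearly reductive.

Let $P\subset K$ be the parabolic subgroup of those $g$ for which $\omega(y)^{-1}g\,\omega(y)$ is polynomial in $y$. Then $P\times\A^1\subset\cK$, and over $y=0$ the action of $\cK$ on $Z\times\A^1$ factors through $P$. We call an ideal or a divisor \emph{invariant} if it is stable under $\cK$ and under rescaling of $y$.

\begin{thm}\label{key}
There is an invariant ideal $\mathfrak b$ on $Z\times\A^1$, supported on $y=0$, whose blow-up $\Omega$ has the following properties.

\noindent\emph{(i)} The divisor of $y$ is a sum of invariant divisors $E_i$. Smooth-locally they have equations $x_i$ which form a coordinate system and satisfy $y=\prod x_i$.

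\noindent\emph{(ii)} The rational map $(z,y)\mapsto\omega(y)^{-1}z$ is a morphism $\Omega\to Z$.
\end{thm}

We first describe charts of $Z$. Number the $P$-orbits $C_1,\dots,C_h$ so that each $C_1\cup\dots\cup C_l$ is closed, and put
\[
Y_l=(Z\times\A^1)\setminus\bigl((C_1\cup\dots\cup C_l)\times0\bigr).
\]
Let $z_0\in C_l$ be a $T$-fixed point, and let $\cN$ be the unipotent radical of the parabolic opposite to its stabilizer. Write $\cN=\cN_{\le0}\,\cN_{>0}$ according to the sign of $\langle\alpha,\omega\rangle$, so that $\cN_{\le0}\subset P$. The open \emph{chart} $\cN z_0$ is the product of $\cN_{\le0}$ and the \emph{slice} $\Sigma=\cN_{>0}\,z_0$. The root coordinates on $\Sigma$ form a tuple $v$ of weight $1$ and a tuple $w$ of weight $2$.

The action map $P\times\Sigma\to Z$ is smooth, $\dim\Sigma=\operatorname{codim}C_l$, and $\omega$ contracts $\Sigma$ to $z_0$. Hence $\Sigma\cap C_l=\{z_0\}$, and $\Sigma\setminus\{z_0\}$ lies in $C_{l+1}\cup\dots\cup C_h$. The charts centered on $C_l$ cover $C_l$, because the closure of any $T$-orbit in $C_l$ contains a $T$-fixed point of $C_l$.

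\begin{lem}\label{weighted}
There is an invariant ideal $\mathfrak c_l$ on $Y_{l-1}$ with support $C_l\times0$ which equals $(y,v)^2+(w)$ on every chart centered on $C_l$.
\end{lem}

\begin{proof}
Let $H$ be the module of forms of a large degree in the Pl\"ucker embedding of $Z$. Write $H=\bigoplus H_d$, where $f\circ\omega(t)=t^df$ for $f\in H_d$. Each chart is the non-vanishing locus of some $f_0\in H_c$, with $c$ depending only on $l$. The module $\bigoplus_dy^{\max(0,c+2-d)}H_d[y]$ consists of the $f$ for which both $f$ and $y^{-c-2}f\circ\omega(y)$ are integral. Its base ideal is therefore invariant.

On a chart this ideal is generated by polynomials of weight $\ge2$, where $y$ has weight $1$. It contains $(y,v)^2+(w)$ because the degree is large. So it equals $(y,v)^2+(w)$. Restrict it to the union of the charts and extend it by the unit ideal.
\end{proof}

Let $Y$ be a smooth quasi-projective $\cO$-scheme with an involution; for us the involution is $\omega(-1)$, acting by conjugation on subgroups of $K$. Let $Y^\natural$ be the scheme over $\Spec\cO[\epsilon]$ whose $R$-points are the morphisms $\Spec R[\eta]/(\eta^2-\epsilon)\to Y$ that are equivariant for $\eta\mapsto-\eta$. It is the fixed locus of an involution on a Weil restriction. As $2$ is invertible, $Y\mapsto Y^\natural$ preserves smooth morphisms, and it clearly preserves products. The points of $\Sigma^\natural$ are given by $(v,w)=(\eta v_0,w)$, with free coordinates $v_0,w$.

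\begin{proof}[Proof of Theorem \ref{key}]
We construct $\Omega_h\to\dots\to\Omega_0=Z\times\A^1$ by blowing up invariant ideals supported on $y=0$. On $\Omega_l$ we keep track of a decomposition into invariant, possibly empty, divisors
\[
\operatorname{div}(y)=E_0+\sum_{i\in A_1}E_i+\sum_{i\in A_2}E_i .
\]
Given local equations $x_i$ with product $y$, put $\epsilon=\prod_{A_1}x_i$. On the double cover $\eta^2=\epsilon$ put
\[
\kappa=\eta\prod_{A_2}x_i,\qquad\rho=\eta x_0,\qquad\zeta=\omega(\kappa)^{-1}z .
\]
Thus $y=\kappa\rho$. We require:
\begin{itemize}
\item[$(1)_l$] $(\zeta,\rho)$ extends to a morphism from the double cover to $Y_l$. In particular $\zeta$ is a point of $Z^\natural$.
\item[$(2)_l$] Smooth-locally one can choose the $x_i$ and a point $p$ of $P^\natural$ over $\epsilon$ such that $(p\zeta,(x_i))$ is a smooth morphism to $Z^\natural\times_{\Spec\cO[\epsilon]}\Spec\cO[(x_i)]$.
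\end{itemize}
For $l=0$ take $A_1=A_2=\varnothing$. Assume that $\Omega_{l-1}$ has been constructed.

\emph{Step 1: the ideal.} Let $\mathfrak d$ be the ideal of functions on $\Omega_{l-1}$ that lie in $(\zeta,\rho)^*\mathfrak c_l$. Another choice of the $x_i$ changes $(\zeta,\rho)$, \'etale-locally, into $(\omega(t)\zeta,t\rho)$ for a unit $t$. So $\mathfrak d$ is globally defined. A point $g$ of $\cK$ acts on $\zeta$ by $\omega(\kappa)^{-1}g\,\omega(\kappa)$, which is a point of $\cK$ over $\rho$. Rescaling $y$ amounts to rescaling $\rho$. So $\mathfrak d$ is invariant.

Near a point of $V(\mathfrak d)$ choose $p$ as in $(2)_{l-1}$. Then $p\zeta$ lies in a chart centered on $C_l$. Write $p\zeta=u\sigma$ with $u\in\cN_{\le0}^\natural$ and $\sigma=(\eta v_0,w)\in\Sigma^\natural$. The functions $v_0,w,(x_i)$ form a coordinate system, and Lemma \ref{weighted} gives
\[
\mathfrak d=\epsilon\,(x_0,v_0)^2+(w).
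\]

\emph{Step 2: the blow-ups.} After each of the following blow-ups we divide $\mathfrak d$ by the equation of the exceptional divisor.

First, for each $i\in A_1$ in turn, blow up $\mathfrak d+\cO(-E_i)$. It is generated by $x_i$ and the current transform of $w$. Altogether $x_i=\hat x_ix_i^+$ and $w=\hat xw'$, where $\hat x=\prod\hat x_i$. Put $\epsilon'=\prod_{A_1}x_i^+$. Then $(\epsilon',w')$ is the unit ideal, so $\mathfrak d$ has become $(x_0,v_0)^2+(w')$.

Next blow up the radical $(x_0,v_0,w')$ of $\mathfrak d$, and write $(x_0,v_0,w')=e\cdot(x_0^+,v_0^+,w'')$. Then $\mathfrak d$ becomes $e(x_0^+,v_0^+)^2+(w'')=(e,w'')$.

Finally blow up $\mathfrak d$, and write $e=\hat ee^+$ and $w''=\hat ew^+$.

Call the result $\Omega_l$. All centers are globally defined and invariant; for the radical we use that $\cK$ is smooth. Define the new $E_0$ by $x_0^+$. Let $A_1^+$ consist of the divisors of $e^+$ and the $x_i^+$ $(i\in A_1)$. Let $A_2^+$ consist of $A_2$ and the divisors of $\hat e$ and the $\hat x_i$. The product of all these equations is $y$. Together with $v_0^+$ and $w^+$ they form a coordinate system on a torsor under a torus.

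\emph{Step 3: the conditions.} Away from $V(\mathfrak d)$ the new divisors are empty and $\kappa$ changes by a unit, so both conditions persist. Over $V(\mathfrak d)$ adjoin square roots of $\hat x,\epsilon',e^+$, and put
\[
\eta=\sqrt{\hat x}\sqrt{\epsilon'},\qquad\eta^+=\sqrt{\epsilon'}\sqrt{e^+},\qquad\theta=\hat e\sqrt{\hat x}\sqrt{e^+}.
\]
Substitution gives $\kappa^+=\theta\kappa$, $\ \eta v_0=\theta\eta^+v_0^+$ and $w=\theta^2w^+$. Therefore
\[
\zeta^+=q\,\sigma^+,\qquad\text{where}\quad\sigma^+=(\eta^+v_0^+,w^+),\quad q=\omega(\theta)^{-1}p^{-1}u\,\omega(\theta).
\]

We claim that $q$ is a point of $P^\natural$. It is regular on the cover by the three square roots, since $p^{-1}u\in P$. Moreover $\omega(\kappa^+)q\,\omega(\kappa^+)^{-1}=\omega(\kappa)p^{-1}u\,\omega(\kappa)^{-1}$ is unchanged by $\eta\mapsto-\eta$. Hence over $y\ne0$ the point $q$ is defined and equivariant on the double cover given by $\eta^+$. The functions on this double cover are a direct summand of those on the larger cover, and the claim follows.

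In particular $\zeta^+$ is a morphism. The ideal $\epsilon'e^+(x_0^+,v_0^+)^2+(w^+)$ is the last transform of $\mathfrak d$, so it is the unit ideal. Thus $(\sigma^+,\rho^+)$ avoids $(z_0,0)$, which proves $(1)_l$. Now pass to the smooth cover given by the universal point $p_1$ of $P^\natural$, and put $p^+=p_1q^{-1}$. Then $p^+\zeta^+=p_1\sigma^+$, and $(2)_l$ follows from the smoothness of $(P\times\Sigma)^\natural\to Z^\natural$.

\emph{Conclusion.} Put $\Omega=\Omega_h$. Then $(2)_h$ gives (i). By $(1)_h$ the function $\rho$ is a unit. So $\omega(y)^{-1}z=\omega(\rho)^{-1}\zeta$ is regular on an \'etale double cover, which gives (ii). There is an invariant effective divisor $E$ on $\Omega$, supported on $y=0$, with $-E$ relatively ample over $Z\times\A^1$. We take for $\mathfrak b$ the direct image of $\cO(-NE)$ for $N$ sufficiently divisible.
\end{proof}

\section{Resolution for one lattice}\label{one}

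Here we treat $I=\{i_0\}$ with $i_0\in\{0,m\}$. This includes case (c) of Theorem \ref{main}.

Use the notation of \S\ref{model} for $j=i_0$, with $c=1$ if $i_0=0$ and $c=\pi$ if $i_0=m$. If $i_0=0$, then $b$ is perfect and symmetric. If $n=2i_0$, then $b$ is perfect and alternating. In these two cases put $\beta=b$. If $n=2i_0+1$, then $b=\beta+\pi\,e^*\otimes e^*$, where $\beta$ is alternating with radical spanned by $e=f_{m+1}$, and $e^*$ is the corresponding coordinate. Put $\delta=1$ if $\beta$ is symmetric and $\delta=2$ otherwise, and let $t=\lfloor s/\delta\rfloor$.

Let $S$ be the restriction of $\beta$ to the universal subbundle $\cU$ on $\Gr(s,V)$. Let $\mathcal I_l$ be its ideal of $l$-minors if $\delta=1$, and of $2l$-Pfaffians if $\delta=2$. The ideals
\[
\cJ_j=\sum_{l=0}^j\pi^{j-l}\mathcal I_l\qquad(1\le j\le t)
\]
depend only on $S$ modulo $\pi$. They are stable under $\cG_{\{i_0\}}$, which acts on $V=(\Lambda_{i_0}\otimes\cO)/(\Pi-\pi)$ and preserves $\beta$ modulo $\pi$ up to a unit. Let $\cX$ be obtained by blowing up $\cJ_1,\dots,\cJ_t$ successively.

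\begin{lem}\label{quadrics}
Locally on $\cX$ we have $\pi=y_1\cdots y_{t+1}$ and $\cJ_j\cO_\cX=(a_1\cdots a_j)$, where $a_j=y_1\cdots y_j$. The scheme $\cX$ is semistable, and the divisors $y_j=0$ are smooth. \'Etale-locally at a point of the special fiber,
\begin{equation}\label{normal}
S=a_1H_1\oplus\dots\oplus a_jH_j\oplus\pi S_2
\end{equation}
for some $j\geq0$. Here the $H_l$ are invertible of size $\delta$, $\pi/a_j$ vanishes at the point, and $\pi/a_{j+1}$ is a unit.
\end{lem}

\begin{proof}
On the frame bundle of $\cU$, the Gram matrix is a smooth morphism to the space of symmetric, resp.\ alternating, matrices. Indeed, the image of its differential at $U$ consists of the $A\pm A^t$, where $A$ is any bilinear form vanishing on $U\times(U\cap\operatorname{rad}\beta)$. This is everything, since $\operatorname{rad}\beta$ is zero in the symmetric case and at most a line in the alternating case.

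Suppose that after $j<t$ blow-ups we have, smooth-locally,
\[
S=a_1H_1\oplus\dots\oplus a_jH_j\oplus a_jS',\qquad\pi=a_j\varpi,
\]
where $y_1,\dots,y_j,\varpi$ and the independent entries of $S'$ form a coordinate system. We have just shown this for $j=0$. Then $\cJ_{j+1}=a_1\cdots a_j\cdot a_j\,(\varpi,S')$. On its blow-up, $\varpi=y_{j+1}\varpi'$ and $S'=y_{j+1}S''$.

Where $\varpi'$ is a unit we have reached \eqref{normal}, and the remaining ideals $\cJ_l=(a_1\cdots a_j\pi^{l-j})$ are invertible. At any other point $S''\neq0$, so we can split off an invertible block of size $\delta$. Passing to the Schur complement is a smooth morphism, so the induction continues. If it reaches $j=t$, then $S'=0$ and we put $y_{t+1}=\varpi$.
\end{proof}

Let $u_1,\dots,u_s$ be a basis as in \eqref{normal}, and put $c_l=a_{\lceil l/\delta\rceil}$. Viewing $S$ as a map $\cU\to\cU^*$, we have
\begin{equation}\label{D}
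\cD:=S(\cU)+\pi\,\cU^*=\bigoplus_lc_l\cO_\cX u_l^* .
\end{equation}

\begin{prop}\label{vertex}
The scheme $\cX$ is an equivariant semistable resolution of $M_{\{i_0\}}$.
\end{prop}

\begin{proof}
By Lemma \ref{criterion} it suffices to show that $\psi$ has image $\cD$. This is clear if $b$ is perfect. Let $n=2i_0+1$. The image lies in $\cD$, so by Nakayama's lemma we may work in the fiber of $\cD$ at a geometric point of the special fiber.

Write $\cU=\cU_1\oplus\cU_2$, where $\cU_2$ is the last block of \eqref{normal}. Then $\cD=S(\cU_1)\oplus\pi\cU_2^*$, and $\pi\cU_1^*$ vanishes in the fiber of $\cD$. In this fiber $\psi(\cU_1)$ surjects onto the first summand, and $\psi(\cU_2\oplus V)$ lies in the second, which we identify with $U_2^*$. Now $\psi(V)$ consists of all functionals vanishing on $U_2\cap\langle e\rangle$. If $e\in U_2$, then $\psi(\cU_2)$ also contains $S_2(e,-)+e^*$, whose value at $e$ is $1$. So $\psi$ is onto $\cD$.
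\end{proof}

\section{Resolution for lattice chains}

We now prove cases (a), (b) and (d) of Theorem \ref{main}, and deduce Corollary \ref{shimura}.

\subsection{Cases (a) and (b)}
Let $i_0=0$ in case (a) and $i_0=m$ in case (b), and keep the notation of \S\ref{one}. The form $b$ is perfect, and its isometry group $K$ acts on $\cX$. Fix a hyperbolic system $v_1,\dots,v_s,v_1^*,\dots,v_s^*$ in $V$. For $1\le j\le t+1$, let $\omega_j(y)$ multiply $v_l$ by $y^{-1}$ and $v_l^*$ by $y$ for $\delta(j-1)<l\le s$, and act trivially on the orthogonal complement of these vectors. The $\omega_j$ lie in a common closed Weyl chamber.

Put $\pr(x+\Pi y)=x$, and define submodules of $V_\cX[1/\pi]$ by
\begin{equation}\label{N}
\pi N=\pr(\cE_{i_0})+\pi^2V_\cX,\qquad N_j=(N\cap a_j^{-1}V_\cX)+a_jV_\cX\quad(0\le j\le t+1).
\end{equation}
Thus $N_0=V_\cX$ and $N_{t+1}=N$.

\begin{lem}\label{lattices}
\'Etale-locally on $\cX$ there is a point $\gamma$ of $K$ such that $N_j=\gamma_jV_\cX$ for all $j$, where $\gamma_j=\gamma\,\omega_1(y_1)\cdots\omega_j(y_j)$.
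\end{lem}

\begin{proof}
At a geometric point write $U=R\oplus U_1$ and $V=(R\oplus R')\perp U_1\perp U_2$, with $R$ and $R'$ isotropic. Since $s\le r$, there is an embedding $U_1\to U_2$ reversing the sign of the form. The sum of its graph and $R'$ is isotropic and in perfect duality with $U$. Lifting it, we find \'etale-locally vectors $r_l^*$ with $b(r_l^*,r_{l'}^*)=0$ and $b(r_l^*,u_{l'})=\delta_{ll'}$.

Put $w_l=\frac12\sum_{l'}S_{ll'}r_{l'}^*$ and $r_l=u_l-w_l$. The $r_l,r_l^*$ form a hyperbolic system; let $V'$ be its orthogonal complement. Then $\cU^\perp=V'\oplus\langle r_l-w_l\rangle$.

By \eqref{normal}, the kernel of $\psi$ is generated by $0\oplus\cU^\perp$ and the elements $(\pi c_l^{-1}u_l,\,c_l^{-1}w_l)$. As $\pr(u,y)=u-\pi y$, we obtain from \eqref{D}
\[
N=\cU^\perp+\langle c_l^{-1}r_l\rangle+\pi V_\cX=V'\oplus\langle c_l^{-1}r_l\rangle\oplus\langle c_lr_l^*\rangle .
\]
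The same formula describes $N_j$, with $c_l$ replaced by $a_{\min(j,\lceil l/\delta\rceil)}$. Choose $\gamma$ with $\gamma v_l=r_l$ and $\gamma v_l^*=r_l^*$.
\end{proof}

For $i\in I$ put $F_i=\langle f_1,\dots,f_i\rangle$ and $i'=i-n$ in case (a). Put $F_i=\langle f_{m+1},\dots,f_{n-i}\rangle$ and $i'=-i$ in case (b). The $F_i$ form an isotropic flag $F$ in $V$, and
\begin{equation}\label{sublattice}
\Lambda_{i'}\otimes\cO=(F_i+\pi^2V)\oplus\Pi V\subset\Lambda_{i_0}\otimes\cO .
\end{equation}
Let $Z$ be the scheme of flags of this type. Let $\mathfrak b_j$ and $\Omega^{(j)}$ be the ideal and the blow-up given by Theorem \ref{key} for $\omega_j$.

Let $\cY$ be an $\cO$-flat $\cX$-scheme with a flag $z$ of subbundles in $N_{j-1}$. Pull back $\mathfrak b_j$ along $(\gamma_{j-1}^{-1}z,y_j)$. Two isometries carrying $(V,\omega_j(y_j)V)$ to $(N_{j-1},N_j)$ differ by a point of $\cK$. By invariance, the resulting ideal is globally defined and depends only on the isometry class of $(N_{j-1},N_j,z)$ and on the ideal $(y_j)$. The same holds for the divisors $E_i$. On the blow-up of this ideal, $z$ extends from the generic fiber to a flag of subbundles in $N_j$.

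Starting with a flag $z$ in $N_0$ and doing this for $j=1,\dots,t+1$, we obtain a scheme $\cY[z]$. Its formation commutes with flat base change. Put $\cX_I=\cX[F]$. The next three lemmas prove cases (a) and (b).

\begin{lem}
The scheme $\cX_I$ is semistable.
\end{lem}

\begin{proof}
Let $\cZ_0=\cX\times Z$, with its universal flag $z$, and let $\cZ_j$ be the result of the first $j$ blow-ups. We show by induction that $\cZ_j$ is semistable, and that its special fiber is the sum of the following smooth divisors: the $E_i$ produced so far, and the $y_l=0$ for $l>j$. We work \'etale-locally on $\cX$.

Choose a Borel subgroup $B\subset K^\circ$ whose roots are $\le0$ on all $\omega_l$, and let $B^-_u$ be the opposite unipotent radical. Conjugation by $\omega_l(y_l)$ maps $B_u^-$ into itself. So $\gamma_{j-1}B_u^-\gamma_{j-1}^{-1}$ preserves $N_0,\dots,N_{j-1}$. Hence $B_u^-$ acts on $\cZ_{j-1}$, preserving the above divisors, and $z'=\gamma_{j-1}^{-1}z:\cZ_{j-1}\to Z$ is equivariant.

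As $\operatorname{Lie}B+\operatorname{Lie}B_u^-=\operatorname{Lie}K$, the morphism $B\times D\to Z$, $(g,x)\mapsto gz'(x)$, is smooth over $k$ for every intersection $D$ of these divisors. Consider a point with $y_j=0$. The equations of the divisors through it define a smooth morphism to $\mathbb T=\Spec\cO[x_1,\dots,x_d]/(x_1\cdots x_d-\pi)$, with $x_1=y_j$. By what we just saw, $B\times\cZ_{j-1}\to Z\times\mathbb T$ is smooth there.

Since $\mathfrak b_j$ is $B$-stable, $B\times\cZ_j$ is locally smooth over the blow-up of $Z\times\mathbb T$ in $\mathfrak b_j$. By Theorem \ref{key}(i), the scheme $\Omega^{(j)}\times_{\A^1}\mathbb T$ is semistable with the required divisors. In particular it is flat over $\cO$, so it equals this blow-up. This completes the induction.

The morphism $K\times\cX\to\cX\times Z$, $(g,x)\mapsto(gx,gF)$, is smooth. The $N_j$ are $K$-equivariant, so the pull-back of $\cZ_{t+1}$ is $K\times\cX_I$. The lemma follows.
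\end{proof}

\begin{lem}
The action of $\cG_I$ on $\cX$ lifts to $\cX_I$.
\end{lem}

\begin{proof}
Let $(g,x)$ be the universal point of $\cG_I\times\cX$. On $(\Lambda_{i_0}/\pi\Lambda_{i_0})\otimes_{\cO_{L_0}}\cO=V/\pi^2V$, the element $g$ induces a similitude of $b$. It fixes $F$ by \eqref{sublattice}. The group of similitudes fixing $F$ is smooth. So, \'etale-locally along the special fiber, this similitude lifts to a unit multiple of an isometry $\tilde g$ with $\tilde gF=F$.

By \eqref{N} we have $N_{gx}=\tilde gN_x$. The ideals $(a_j)$ are $\cG_I$-stable, so also $N_{j,gx}=\tilde gN_{j,x}$. Thus $\tilde g$ identifies the data at $x$ with the data at $gx$. Hence all the centers and all the divisors are $\cG_I$-stable.
\end{proof}

\begin{lem}
The identity of $X$ extends to a morphism $\cX_I\to M_I$.
\end{lem}

\begin{proof}
Let $i\in I$, and work on $\cX_I$. By \eqref{N} and \eqref{sublattice} there is an exact sequence
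\[
0\to(\Lambda_{i'}\otimes\cO_{\cX_I})/\cE_{i'}\to(\Lambda_{i_0}\otimes\cO_{\cX_I})/\cE_{i_0}\to V/(F_i+\pi N)\to0 .
\]
The middle term is locally free by Proposition \ref{vertex}. By construction $N\cap F_i[1/\pi]$ is a subbundle of $N$. The last term is therefore the cokernel of an injective map of vector bundles,
\[
\pi:N/(N\cap F_i[1/\pi])\longrightarrow V/F_i .
\]
So it has Tor-dimension $\le1$, and the first term is locally free. Thus $\cE_{i'}$ is a subbundle, and hence so is $\cE_i$.
\end{proof}

\subsection{Case (d)}
Let $s=1$ and $I=\{i_1<\dots<i_c\}$. By cases (a) and (b) we may assume $0<i_1$ and $2i_c<n$. Let $u=\sum u_je_j$ span $U$. Let $\mathfrak u_j$ be the fractional ideal generated by the coordinates of $u$ in $\Lambda_j$, and put $q_i=\sum_{i<j\le n-i}u_ju_{j^*}$. For $\Lambda_i$, with $b$ defined by $\pi\phi$, we have $b(u,u)=\pi q_i$ and $b(V,u)=\mathfrak u_{n-i}$. So if $\mathfrak u_i$ is invertible, Lemma \ref{criterion} says that $\cE_i$ is a subbundle if and only if
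\begin{equation}\label{ideal}
(q_i)+\mathfrak u_i\mathfrak u_{n-i}\quad\text{is invertible.}
\end{equation}

Let $\cY$ be the closure of $X$ in $\mathbb P(\Lambda_{n-i_1})\times\prod_{i\in I}\mathbb P(\Lambda_i)$. It arises from $\mathbb P(\Lambda_{i_1})$ by blowing up a flag of linear subspaces of the special fiber. On a torsor under a torus we can therefore write
\[
\pi=x_0\cdots x_c,\qquad\mathfrak u_{i_l}=(g_l),\qquad\mathfrak u_{n-i_1}=(g_cx_c),\qquad g_l=x_1\cdots x_{l-1},
\]
and, for $l<c$,
\[
(u_j)_{i_l<j\le i_{l+1}}=g_l\mathbf a_l,\qquad(u_{j^*})_{i_l<j\le i_{l+1}}=g_c\mathbf b_l,\qquad(u_j)_{i_c<j\le n-i_c}=g_c\mathbf z .
\]
The $x_l,\mathbf a_l,\mathbf b_l,\mathbf z$ form a coordinate system. The ideals $(x_l,\mathbf a_l)$ and $(x_c,\mathbf z,\mathbf b_1,\dots,\mathbf b_{c-1})$ are unit ideals.

We have $q_{i_l}=g_lg_cQ_l$, where $Q_c$ is a non-degenerate quadratic form in $\mathbf z$ and $Q_l=x_lQ_{l+1}+2\,\mathbf a_l\cdot\mathbf b_l$. Up to an invertible factor, the ideal \eqref{ideal} for $i=i_l$ is
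\[
\mathfrak k_l=(x_c,\mathbf b_1,\dots,\mathbf b_{l-1},Q_l),
\]
and $\mathfrak k_1\subset\dots\subset\mathfrak k_c$.

Suppose that at a point of $V(\mathfrak k_l)$ all derivatives of $Q_l$ with respect to the $\mathbf a,\mathbf b,\mathbf z$ vanish. Then $\mathbf a_l=\mathbf b_l=0$, so $x_l\neq0$ and the derivatives of $Q_{l+1}$ vanish as well. Continuing, we find $x_c=0$, $\mathbf z=0$ and all $\mathbf b_j=0$, which is impossible.

Hence there are local coordinates $x_0,\dots,x_c,t_1,t_2,\dots$ in which each non-trivial $\mathfrak k_l$ is $(x_c,t_1,\dots,t_{d_l})$, with $d_1\le d_2\le\cdots$. Blowing up $\mathfrak k_c,\dots,\mathfrak k_1$ in this order preserves this shape, up to invertible factors, and yields a semistable scheme. By \eqref{ideal}, each blow-up is the closure of the graph of the rational map to $M_{\{i_l\}}$. So each is equivariant, and the result maps to $M_I$. This proves case (d).

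\begin{proof}[Proof of Corollary \ref{shimura}]
Each of our resolutions carries a $\cG_I$-equivariant ample line bundle, and its special fiber is a sum of $\cG_I$-stable smooth divisors. Its pull-back to the $\cG_I$-torsor over the given scheme therefore descends, together with these divisors. This is a linear modification in the sense of \cite[\S2]{P}.
\end{proof}

\section{Obstructions}

It remains to prove the two negative statements. We may assume that $k$ is algebraically closed.

\subsection{Levels containing neither $0$ nor $m$}

\begin{proof}[Proof of Theorem \ref{main}\emph{(ii)}]
Let $L'/L$ have odd ramification index $e$. Suppose that $\cX$ is a $\cG_I^\circ$-equivariant semistable resolution over $\cO_{L'}$. Fix $i\in I$, with basis $f_1,\dots,f_n$ of $\Lambda_i$, and put $j=\max I+1$. The hypotheses say that $\min I\geq1$ and $2j<n$.

Let $\Gm\subset\cG_I^\circ$ act with weight $1$ on $W^{(1)}=\langle f_1,f_j\rangle$, with weight $-1$ on $W^{(-1)}=\langle f_n,f_{j^*}\rangle$, and trivially on the orthogonal complement $W^{(0)}$. Define $\gamma$ by
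\[
f_1\mapsto f_n,\qquad f_n\mapsto-f_1,\qquad f_j\leftrightarrow f_{j^*},
\]
and let it act on $W^{(0)}$ as the reflection in $e_{m+1}$ if $n$ is odd, and in $e_m+e_{m+1}$ if $n$ is even. Then $\gamma$ lies in $\mathrm{SU}(W)$ and fixes the chain, so $\gamma\in\cG_I^\circ(\cO_{L_0})$. It normalizes $\Gm$. As $\cG_I^\circ$ has connected fibers, $\gamma$ and $\Gm$ preserve every component $D$ of the special fiber of $\cX$.

Let $\cY\subset\cX$ be the closure of the fixed component
\[
\mathbb P(W^{(1)})\times\mathbb P(W^{(-1)})\times\Gr(s-2,W^{(0)})\subset X^{\Gm}.
\]
At a closed point of $\cY$, choose $\Gm$-eigenvectors forming a regular system of parameters of the completed local ring of $\cX$, including equations of the components $D$. The fixed locus is cut out by the parameters of non-zero weight. Since $\pi\neq0$ on $\cY$, the equations of the $D$ have weight zero. So $\cY$ is regular, and each $D\cap\cY$ is a regular divisor on $\cY$.

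On the open subset $\cY^\circ$ where the weight $\pm1$ parts of $\cE_i$ are graphs $\{A_{\pm1}v+\Pi v\}$, we claim that
\begin{equation}\label{surface}
A_1=\begin{pmatrix}a'&-xa'\\y&-a'\end{pmatrix},\quad A_{-1}=\begin{pmatrix}a&ya\\x&-a\end{pmatrix},\qquad aa'=\pi^2,\quad a'-a=xy,
\end{equation}
for regular functions $a,a',x,y$. Indeed, such matrices have trace $0$ and square $\pi^2$, and they satisfy
\[
(A_1\mp\pi)^t\,\diag(\mp1,\pi)\,(A_{-1}\pm\pi)=0 .
\]
By \eqref{E} they define a monomorphism from the surface \eqref{surface} over $L'$ to $\mathbb P^1\times\mathbb P^1$. It is birational, so the identities hold generically on $\cY^\circ$, and hence everywhere. Conjugation by $\gamma$ acts as $(a,a',x,y)\mapsto(a',a,y,-x)$.

Put $c=a/\pi$, so that $a'=\pi/c$ and $y=\pi(c^{-1}-c)/x$. Choose a $\gamma$-stable subspace $U^{(0)}\subset W^{(0)}$ of dimension $s-2$. The function field of $\mathbb P^1\times\mathbb P^1\times\{U^{(0)}\}$ is $L'(c,x)$. Let $\nu$ be the Gauss valuation on it for which $c$ and $x^2/\pi$ are units with algebraically independent residues. Then $c^{-1}$ and $y^2/\pi$ have the same property, so $\nu$ is $\gamma$-invariant. Its center $\xi\in\cY$ is thus fixed by $\gamma$. It lies in $\cY^\circ$, because $a,a',x,y$ are $\nu$-integral.

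Every component of the special fiber of $\cY$ through $\xi$ is the unique component of some $D\cap\cY$ through $\xi$. It is therefore $\gamma$-stable. For the order of vanishing along it we have $\operatorname{ord}\pi=e$, and \eqref{surface} gives
\[
\operatorname{ord}a=\operatorname{ord}a'=e,\qquad2\operatorname{ord}x=\operatorname{ord}(xy)\geq e .
\]
As $e$ is odd, $\operatorname{ord}(x^2/\pi)>0$. Since $\cY$ is regular, $x^2/\pi$ is regular at $\xi$ and vanishes there. This contradicts $\nu(x^2/\pi)=0$.
\end{proof}

\subsection{The model of Richarz}
Let $n=2m+1$. The scheme $\mathcal M_s^\wedge$ of \cite[\S5.2]{Ri} classifies points $(\cE_m,\cE_{m+1})$ of the wedge local model together with a subbundle $\mathcal H\subset\cE_{m+1}$ of rank $s$ such that $(\Pi+\pi)\cE_{m+1}\subset\mathcal H$ and $(\Pi-\pi)\mathcal H=0$. The obstruction to flatness is a parity condition, as it is for even $n$ in \cite{ZZ1}.

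\begin{proof}[Proof of Proposition \ref{richarz}]
For $\Lambda_{m+1}$ and $c=-\pi^2$ we have $b=e^*\otimes e^*+\pi\beta$, where $\beta$ is alternating with radical spanned by $e=f_{m+1}$.

Consider a $k$-point in the closure of the generic fiber. It lifts to a point over a discrete valuation ring $R$, flat over $\cO$, with $\mathcal H=(\Pi+\pi)\,\cU$. Assume that $e^*(\cU)=R$, and write $\cU=Ru_0\oplus\cU_1$ with $e^*(u_0)=1$ and $e^*(\cU_1)=0$. By Lemma \ref{criterion}, the rank of $\Pi$ on the reduction of $\cE_{m+1}$ is the dimension of the image in $\cU/\mathfrak m_R\,\cU$ of
\[
\{u\in\cU\mid b(u,-)\in\pi Ru_0^*\oplus\pi^2\cU_1^*\}=\pi Ru_0\oplus\{u\in\cU_1\mid\beta(u,\cU_1)\subset\pi R\}.
\]
The non-zero elementary divisors of an alternating form come in pairs. So this rank is congruent to $s-1$ modulo $2$.

Now let $s\geq2$. Over $k$, let $\cE_m$ and $\cE_{m+1}$ be spanned, in the respective standard bases, by the $f_l$ with $l\le s-2$ and the $\Pi f_l$ with $l\le n-s+2$. They are orthogonal and compatible with the transition maps, and $\Pi$ has square zero and rank $s-2$ on them. Together with $\mathcal H=\langle\Pi f_1,\dots,\Pi f_{s-1},\Pi f_{m+1}\rangle$ they define a $k$-point of $\mathcal M_s^\wedge$. Any lift would satisfy $e^*(\cU)=R$, but the rank has the wrong parity. So this point is not in the closure of the generic fiber.
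\end{proof}

\end{document}
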